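# Every interval exchange transformation has singular spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every interval exchange transformation and every translation flow has purely singular spectrum and is spectrally disjoint from all mixing systems. More precisely, the maximal spectral type is carried by a set of Hausdorff dimension at most $1-c$, and the autocorrelation of every unit vector has upper limit at least $c$ in modulus. The constant $c>0$ depends only on the number of intervals, or on the topology of the marked surface.

## 1. Introduction

An interval exchange transformation (IET) on $d$ intervals is a bijection $T$ of $[0,1)$ which is a translation on each of $d$ intervals partitioning $[0,1)$.

**Theorem A.** *For every $d$ there is $c_d>0$ such that every IET $T$ on $d$ intervals has the following properties.*

1. *For every $f\in L^2[0,1)$, we have $\limsup_{n\to\infty}|\langle f\circ T^n,f\rangle|\ge c_d\|f\|^2$.*
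2. *All spectral measures of $T$ are carried by one Borel set of Hausdorff dimension at most $1-c_d$.*

*In particular, $T$ has purely singular spectrum and is spectrally disjoint from every mixing transformation.*

No minimality, ergodicity or Diophantine condition is assumed. The theorem also applies to any nonatomic invariant probability measure, whose distribution function conjugates $T$ to an IET with Lebesgue measure.

We prove a more general statement about flows. A *twisted surface* consists of a closed connected translation surface $X$ of genus $g$, a nonempty finite set $\Sigma$ containing its cone points, and a flat Hermitian line bundle $L$ over $X^\circ=X\setminus\Sigma$. Its *complexity* is $3g-3+|\Sigma|$. Parallel transport along the vertical flow defines a unitary group $V_t=e^{itA}$ on $L^2(X,L)$. Spectral measures are defined by $\langle V_tf,f\rangle=\int e^{i\lambda t}\,d\sigma_f(\lambda)$. For trivial $L$ this is the usual translation flow.

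**Theorem B.** *For every $\xi$ there is $c>0$ such that every twisted surface of complexity at most $\xi$ has the following properties.*

1. *For every $f\in L^2(X,L)$, we have $\limsup_{t\to\infty}|\langle V_tf,f\rangle|\ge c\|f\|^2$.*
2. *All the measures $\sigma_f$ are carried by one Borel set of Hausdorff dimension at most $1-c$.*

This covers the billiard flow in every direction of every rational polygon. It also covers translation flows along pseudo-Anosov foliations. The constants come from compactness and are not effective.

### Previous results

Katok [K] proved that no IET is mixing. Veech [V2] proved that *almost every* IET is rigid, and hence has singular spectrum. The question of which spectral properties hold for *every* IET is attributed to [V2].

Whether every IET has singular spectrum is Question 1 of El Abdalaoui [EA]. Farhangi, Moreira and Zelada [FMZ, §8] record it as open in 2026. They also ask whether every IET is spectrally disjoint from every mixing system. Berk [B] answered both questions for three intervals in October 2026; see also the remarks in [EA]. Theorem A answers both for all $d$.

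Singularity criteria for classes of substitutions appear in [BS3, RS]. Finite rank and partial rigidity, the classical general properties of IETs, do not suffice: the Rudin–Shapiro system has both, and it has a Lebesgue component [Q, EA].

Motivated by a question of Sinai on the local behaviour of spectral measures, Bufetov and Solomyak [BS1] and Forni [F] proved the following. For Masur–Veech almost every surface of genus at least two, the spectral measures of Lipschitz functions have lower local dimension at least some $\gamma>0$ at every $\lambda\ne0$. To my knowledge, no upper bound below $1$ was known even for typical flows. Theorem B and the mass distribution principle give one.

**Corollary C.** *In each stratum of genus at least two there are $\gamma,c>0$ such that, for almost every surface and every Lipschitz $f$ of mean zero,*
$$\gamma\le\liminf_{r\to0}\frac{\log\sigma_f([\lambda-r,\lambda+r])}{\log r}\le1-c\qquad\text{for }\sigma_f\text{-a.e. }\lambda .$$

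### Method

Call $f\neq0$ a *decaying vector* if $\langle V_tf,f\rangle\to0$ as $t\to\infty$. Renormalizing a decaying vector produces, on a limit surface, identities
$$\sum Q_{ij}\,C(a_i,a_j)=1 .$$
Here the $C(a_i,a_j)$ are generating series for the correlations of step functions, and the $Q_{ij}$ are bounded band-limited functions on a torus of characters. This torus also underlies the twisted cocycles of [BS2, F].

The main step is Proposition 4.3. It says that the right side of any such identity is a fixed linear expression in the *jumps* of the step functions across separatrices. Correlations scale under the Teichmüller flow and jumps do not. This gives a contradiction when the Teichmüller orbit is bounded (§5). Unbounded orbits are handled by induction on the complexity, and the uniform bounds follow by compactness (§§6–7).

## 2. Conventions

**Theorem B implies Theorem A.** Glue the vertical sides of a unit square to each other, and glue the top to the bottom by $T$. Mark the endpoints of the intervals. The resulting surface has $2g-2+|\Sigma|=d$, so its complexity is at most $2d$. For $F(x,s)=f(x)$, integer $n$ and $0\le s\le 1$,
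$$\langle V_{n+s}F,F\rangle=(1-s)\langle f\circ T^n,f\rangle+s\langle f\circ T^{n+1},f\rangle .$$
Also, $\sigma_f$ is the image of $\sigma_F$ under $\lambda\mapsto e^{i\lambda}$. This gives (1) and (2). A spectral component shared with a mixing system would contradict (1).

We use standard facts about translation surfaces, for which see [Y]. Rescaling horizontally, we give all surfaces area one. From now on $d=2g-2+|\Sigma|$. The total angle at $\Sigma$ is $2\pi d$, so there are $d$ upward and $d$ downward separatrices. A triangulation by saddle connections has $3d$ edges and $2d$ triangles.

Strata include the marked points. On a compact subset of a stratum, diameters are bounded, saddle connection lengths are bounded below, and there are triangulations with bounded edges.

The Teichmüller flow is $g_t=\operatorname{diag}(e^t,e^{-t})$. We identify $X$ and $g_tX$ as measure spaces. The spectral measure of $f$ on $g_tX$ is then the image of $\sigma_f$ under $\lambda\mapsto e^t\lambda$.

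Let $U_s$ be the unitary group of the horizontal flow on $X$. Let $\Pi$ be a rectangle of width $w$, with horizontal and vertical sides, immersed in $X^\circ$ with multiplicity at most $k$. Let $\bar f$ be the average of $f$ over the horizontal segments of $\Pi$, taken in a parallel trivialization. Then
$$\int_\Pi|f-\bar f|^2\le2k\sup_{|s|\le w}\|U_sf-f\|^2. \tag{2.1}$$
For fixed $f$ and $k$, the right side tends to $0$ with $w$.

## 3. Linear relations between series

Let $\Gamma\subset\mathbb R$ be a nonzero finitely generated subgroup, and let $y:\Gamma\to\mathbb R$ be the inclusion. Let $\mathbb T$ be the dual torus of $\Gamma$, with Haar measure. Write $z^h$ for the character of $\mathbb T$ given by $h\in\Gamma$. Each $v\in\operatorname{Hom}(\Gamma,\mathbb R)$ defines an element $e^{iv}\in\mathbb T$.

We consider formal series $\sum F(h)z^h$, and identify functions on $\mathbb T$ with their Fourier series. The *support* of a series is a subset of $\Gamma$. A series is *locally finite* if its support meets every bounded interval in a finite set. The *$v$-width* of a scalar or vector series is the diameter of the image of its support under $v$.

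Let $\mathcal A$ be the ring of functions in $L^\infty(\mathbb T)$ whose series has bounded support. The product of a series of bounded support and a locally finite series is defined coefficientwise by finite sums.

A nonzero $Q\in\mathcal A$ is nonzero almost everywhere. Indeed, along almost every orbit of the ergodic flow $\theta\mapsto\theta e^{isy}$, it agrees almost everywhere with an entire function of $s$. So $\mathcal A$ is an integral domain. By considering minors, vectors in $\mathcal A^N$ are independent over $\mathcal A$ exactly when their values are linearly independent almost everywhere.

**Lemma 3.1.** *Let $v\in\operatorname{Hom}(\Gamma,\mathbb R)$ and $w>0$. Let $F_1,\dots,F_N$ be locally finite series with $|v|\le w$ on their supports. If the module*
$$\mathcal R=\Big\{R\in\mathcal A^N:\ \sum R_iF_i=0\Big\}$$
*has rank $k$, then it contains $k$ independent elements of $v$-width at most $6Nw$.*

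The proof adapts the von Neumann dimension argument by which, on an amenable group, square-summable solutions of a finite-range equation yield finitely supported ones (see [El]).

*Proof.* Let $k'$ be the rank of the set of elements of $\mathcal R$ of $v$-width at most $6Nw$.

**Step 1: making solutions bounded.** Suppose that $R\in L^2(\mathbb T)^N$ and that $(v,y)$ is bounded on its support. We claim that $bR$ is bounded for some nonzero $b\in\mathcal A$ of $v$-width at most $w$.

Let $\mathbb R^2$ act on $\mathbb T$ by $\theta\cdot u=\theta e^{i(u_1v+u_2y)}$. The function $R$ equals its convolution, along this action, with a suitable Schwartz function. Using that representative,
$$|R(\theta\cdot u)|\le C(1+|u|)^3M(\theta),\qquad M(\theta)=\int\frac{|R(\theta\cdot u')|}{(1+|u'|)^{3}}\,du'.$$
The function $M$ is integrable. Choose a set $B$ of positive measure on which it is bounded. Put $b(\theta)=\int1_B(\theta\cdot u)\kappa(u)\,du$, where $\kappa\ge0$ is a nonzero Schwartz function whose Fourier transform is supported in the ball of radius $w/2$. Then $|bR|\le C'\int(1+|u|)^3\kappa(u)\,du$, which proves the claim.

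**Step 2: a dimension function.** Let $\pi:\Gamma\to\mathbb R^n$ be a homomorphism. Consider bounded measurable fields of operators $G_u:\ell^2(\Gamma)^N\to\ell^2(\Gamma)^{N'}$, indexed by $u\in\mathbb R^n$, which are *equivariant*: $G_{u+\pi(h)}=z^hG_uz^{-h}$. For a positive field put
$$\operatorname{Tr}G=\int_{\mathbb R^n}\sum_i\langle G_u\delta_i,\delta_i\rangle\,du,$$
where the $\delta_i$ are the standard basis vectors at $0\in\Gamma$.

Expanding in matrix coefficients and translating $u$ gives $\operatorname{Tr}G^*G=\operatorname{Tr}GG^*$. Define the dimension of an equivariant field of closed subspaces as the trace of its projection. By polar decomposition, the source of an injective equivariant map has dimension at most that of the target. For a map with dense range the opposite inequality holds.

For a Borel set $P\subset\mathbb R^n$, let $\ell^2(P)$ denote the field $u\mapsto\ell^2(\pi^{-1}(P+u))$. Its dimension is the Lebesgue measure $|P|$.

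**Step 3: counting.** Put $J=[0,l]$ and $I=[0,5Nw]$. We use $P=J$ with $\pi=y$, and $P=I\times J$ with $\pi=(v,y)$. In both cases
$$\ell^2(P)^N=\operatorname{Sol}(P)\oplus\operatorname{Eq}(P).$$
Here $\operatorname{Sol}(P)$ consists of the solutions of $\sum R_iF_i=0$. The field $\operatorname{Eq}(P)$ is the closed span of the *equation vectors* $(\overline{F_i(h-\cdot)})_i$, for $h\in\Gamma$, restricted to $\pi^{-1}(P+u)$. Each equation vector has finite support and $v$-width at most $2w$.

Choose independent $R^1,\dots,R^k\in\mathcal R$, supported in some interval $[-D,D]$. The map $(b_j)\mapsto\sum b_jR^j$ embeds $\ell^2([D,l-D])^k$ in $\operatorname{Sol}(J)$. Hence
$$\dim\operatorname{Eq}(J)\le(N-k)l+2kD .$$

Let $I^+$ be the $2w$-neighbourhood of $I$. For $u\in\mathbb R^2$, let $\mathcal G_u$ be the closed span of those equation vectors of $\operatorname{Eq}(J)_{u_2}$ whose support meets $v^{-1}(I+u_1)$. They are supported in $v^{-1}(I^++u_1)$. So the projection onto $\mathcal G_u$ is at most the compression, to that set, of the projection onto $\operatorname{Eq}(J)_{u_2}$. Restriction maps $\mathcal G$ densely into $\operatorname{Eq}(I\times J)$. Taking traces gives
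$$\dim\operatorname{Eq}(I\times J)\le\dim\mathcal G\le(|I|+4w)\dim\operatorname{Eq}(J).$$

Finally, choose $k'$ independent elements of $\mathcal R$ of $v$-width at most $6Nw$, and $k'$ coordinates in which their minor is nonzero. By Step 1, the values of any element of $\operatorname{Sol}(I\times J)_u$ lie almost everywhere in the span of their values. Projection onto the chosen coordinates is therefore injective on $\operatorname{Sol}(I\times J)_u$. Thus $\dim\operatorname{Sol}(I\times J)\le k'|I|l$.

Combining the three estimates,
$$(N-k')|I|\,l\le(|I|+4w)\big((N-k)l+2kD\big).$$
Letting $l\to\infty$ gives $k-k'\le4wN/|I|<1$. ∎

## 4. Correlations and jumps

Let $(Y,\Sigma,L)$ be a twisted surface without vertical saddle connections. Put $H=H_1(Y,\Sigma;\mathbb Z)$, $y(\gamma)=\int_\gamma dy$ and $\Gamma=y(H)$. Then $\mathbb T$ is a subtorus of the character group $\widehat H$.

### 4.1. Step functions

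Let $\widetilde Y$ be the space of pairs $(p,[c])$, where $c$ is an integral 1-chain whose boundary is $p$ modulo $\Sigma$, and $[c]$ is its class modulo boundaries. This is a possibly disconnected cover of $Y$ with deck group $H$. The points over each point of $\Sigma$ are labelled by $H$. The cover carries the *height* function $\int_cdy$.

Call a vertical leaf of $\widetilde Y$ *regular* if it avoids the points over $\Sigma$. Let $\mathcal H$ be the Hilbert space of assignments of a parallel section of $L$ to each regular leaf, square integrable for the transverse measure $|dx|$. The group $H$ acts unitarily on $\mathcal H$.

An *arc* is a lift to $\widetilde Y$ of a piecewise geodesic path with endpoints in $\Sigma$ and interior in $Y^\circ$, together with a parallel section of $L$ along its interior. An arc defines an element of $\mathcal H$: to each leaf, assign the signed sum of the values of the section at the crossings. Let $\mathcal M_0$ be the linear span of these *step functions*.

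The edges of any triangulation generate $\mathcal M_0$ as a $\mathbb C[H]$-module. To see this, cut an arc where it meets the edges. At each cut insert a detour along the edge to an endpoint and back. Each resulting piece joins two vertices inside one triangle, so it defines a multiple of the step function of an edge.

Fix a character $\chi\in\widehat H$. Using the ring homomorphism $\gamma\mapsto\chi(\gamma)z^{y(\gamma)}$, put
$$\mathcal M=\mathcal M_0\otimes_{\mathbb C[H]}\mathbb C[\Gamma].$$

### 4.2. Two pairings

For $a,b\in\mathcal M_0$, define the locally finite *correlation series*
$$C(a,b)=\sum_{\gamma\in H}\langle a,\gamma b\rangle\,\chi(\gamma)z^{y(\gamma)} .$$

Lift each of the $d$ upward separatrices so that its initial point has label $0$, and fix a unit parallel section along it. The *jump* of $a$ at a translate of one of these lifts is the limit of $a$ on regular leaves to its right, minus the limit on the left. Let $j_\gamma(a)\in\mathbb C^d$ be the vector of jumps at the $\gamma$-translates. Put
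$$\Theta^+(a)=\sum_{\gamma\in H}j_\gamma(a)\,\chi(\gamma)z^{y(\gamma)} .$$

Suppose $a$ comes from a lifted saddle connection. A crossing with the interior of an upward separatrix contributes equally to the two limits. So a jump can occur only at a separatrix whose initial point is an endpoint of the connection or lies vertically above it. A vertical segment of length $h$ in $Y$ crosses a given saddle connection $O(1+h)$ times. Consequently the support of $\Theta^+(a)$ is bounded below, and
$$\sum_{y(\gamma)\le h}|j_\gamma(a)|=O(1+|h|). \tag{4.1}$$
For connections of bounded length starting at label $0$, with unit sections, both bounds are uniform over compact subsets of the stratum.

Define $\Theta^-$ in the same way with downward separatrices. Its support is bounded above. Write $(\sum F(h)z^h)^*=\sum\overline{F(h)}z^{-h}$, and put
$$\Theta(a,b)=\Theta^+(a)\otimes\Theta^-(b)^* .$$
This is a locally finite series with coefficients in $E=\mathbb C^d\otimes\mathbb C^d$, and its support is bounded below.

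The maps $\Theta^\pm$ extend $\mathbb C[\Gamma]$-linearly to $\mathcal M$. Both pairings extend to $\mathcal M$ and obey the same rule:
$$C(pa,qb)=pq^*C(a,b),\qquad\Theta(pa,qb)=pq^*\Theta(a,b)\qquad(p,q\in\mathbb C[\Gamma]). \tag{4.2}$$

For $\eta>0$ write $F_\eta=\sum F(h)e^{-\eta h}z^h$. By (4.1), $\Theta^+(a)_\eta$ and $\Theta(a,b)_\eta$ are absolutely convergent Fourier series. The map $Q\mapsto Q_\eta$ is a ring automorphism of $\mathcal A$: on a bounded interval, the multiplier $e^{\mp\eta h}$ agrees with the Fourier transform of a Schwartz function.

The next lemma is where we use the topology of surfaces. It says that the jumps determine an element of $\mathcal M$ up to torsion.

**Lemma 4.1.** *The module $\mathcal M$ has rank $d$. It contains independent families $\alpha_1,\dots,\alpha_d$ and $\beta_1,\dots,\beta_d$ such that, for large $\eta$, the vectors $\Theta(\alpha_i,\beta_j)_\eta(\theta)$ form a basis of $E$ for every $\theta\in\mathbb T$.*

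*Proof.* A triangulation gives $3d$ generators and $2d$ triangle relations. The coefficients in these relations have the form $\zeta z^h$ with $|\zeta|=1$.

In a linear dependence between the triangle relations, the coefficients of adjacent triangles differ by such a factor. Follow a loop with nonzero $dy$-period; one exists because $dy$ is a nonzero harmonic form. It shows that each coefficient $p$ satisfies $p=\zeta z^hp$ with $h\neq0$, so $p=0$. The relations are therefore independent, and the rank is at most $d$.

Choose a saddle connection leaving the initial point of the $i$-th lifted upward separatrix, in the open quadrant to its right. Apart from that initial point, every point on or above the connection has positive height. With a suitable section it defines an element $\alpha_i$ with
$$\Theta^+(\alpha_i)=e_i+(\text{terms with positive exponents}).$$
Thus $\Theta^+(\alpha_i)_\eta\to e_i$ uniformly as $\eta\to\infty$. In particular, the $\alpha_i$ are independent. Downward separatrices give the $\beta_j$ in the same way. ∎

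### 4.3. Admissible surfaces

Identify $\mathfrak t=\operatorname{Hom}(\Gamma,\mathbb R)$ with the annihilator of $\ker y$ in $H^1(Y,\Sigma;\mathbb R)$. It is the smallest rational subspace containing $y$.

Call $v\in\mathfrak t$ *thin* if for every $w>0$ there is a triangulation with the following property: $|v(\gamma)|\le w$ for every path $\gamma$ from $\Sigma$ to $\Sigma$ consisting of a piece of an edge, a vertical segment of any length, and a piece of an edge. Trivial pieces are allowed.

Call $Y$ *admissible* if it has no vertical saddle connections and the elements $e^{iv}$, with $v$ thin, generate a dense subgroup of $\mathbb T$.

**Lemma 4.2.** *Every nonempty compact $g_t$-invariant subset $\mathcal K$ of a stratum contains an admissible surface.*

*Proof.* Surfaces in $\mathcal K$ have no vertical or horizontal saddle connections. Passing to a finite cover of the stratum, we may assume that they have no automorphisms. Choose an ergodic invariant probability measure on $\mathcal K$, and a continuous Euclidean norm on the flat bundle $H^1(Y,\Sigma;\mathbb R)$. Apply the two-sided Oseledets theorem to parallel transport. Write $\|v\|_t$ for the norm of $v$ at $g_tY$.

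Let $S\subset\mathfrak t$ be the sum of the Oseledets spaces of $\mathfrak t$ with negative exponents. Let $\mathfrak s\subset\mathfrak t$ be the smallest rational subspace containing $S$. Both $\mathfrak s$ and $\mathfrak t$ are measurable invariant rational subbundles.

On such a subbundle, the determinant of transport is the ratio of the covolumes of the integer lattice at the two ends. By Poincaré recurrence, its exponents sum to zero. Since $\mathfrak s$ contains all the negative Oseledets spaces of $\mathfrak t$, it must contain all the positive ones as well. Now $\|y\|_t\asymp e^t$ for all real $t$, so $y\in\mathfrak s$. Hence $\mathfrak s=\mathfrak t$, and $e^{iS}$ is dense in $\mathbb T$.

It remains to show that each $v\in S$ is thin. This is the usual telescoping argument for stable classes, as in [MMY]. We have $\|v\|_k\le Ce^{-\delta k}$ for $k\ge0$, with $\delta>0$. For each point $p$, choose a path $c_k(p)$ from $\Sigma$ to $p$ of bounded length on $g_kY$. Then $c_k(p)-c_{k+1}(p)$ is a relative cycle of bounded length on $g_kY$, so $v$ is $O(e^{-\delta k})$ on it.

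Take a triangulation with bounded edges on $g_nY$. Let $\gamma$ be a path as in the definition, with vertical part from $p$ to $q$. That part has length at most one on $g_{n'}Y$ for some $n'\ge n$. Inserting the paths $c_k(p)$ and $c_k(q)$ for $n\le k\le n'$ gives
$$|v(\gamma)|\le C'\sum_{k\ge n}e^{-\delta k}.$$
This tends to zero as $n\to\infty$. ∎

### 4.4. The main proposition

A *relation* is an identity $\sum_jQ_j\,C(a_j,b_j)=p$, where the sum is finite, $Q_j,p\in\mathcal A$ and $a_j,b_j\in\mathcal M$.

**Proposition 4.3.** *Let $Y$ be admissible, and let $L$ and $\chi$ be arbitrary. There is a linear functional $\ell:E\to\mathbb C$ such that every relation satisfies, coefficient by coefficient,*
$$p=\ell\Big(\sum_jQ_j\,\Theta(a_j,b_j)\Big).$$

*Proof.* Fix $\eta$ as in Lemma 4.1. To each relation associate the bounded function
$$\Psi=\Big(\sum_jQ_j\Theta(a_j,b_j),\ p\Big)_\eta:\ \mathbb T\to E\oplus\mathbb C .$$
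By (4.2), expressing the $a_j$ and $b_j$ in terms of other elements of $\mathcal M$ does not change $\Psi$. Multiplying the relation by $Q\in\mathcal A$ multiplies $\Psi$ by $Q_\eta$.

**Step 1: a field of subspaces.** By Lemma 4.1, every relation can be written in the form
$$\sum Q_{ij}C(\alpha_i,\beta_j)=p$$
after multiplication by a nonzero element of $\mathbb C[\Gamma]$. Choose a maximal independent family of relations of this form, regarded as vectors $((Q_{ij}),p)$. Let $k$ be its size, and let $W(\theta)$ be the span of the corresponding vectors $\Psi(\theta)$. For every relation, $\Psi(\theta)\in W(\theta)$ almost everywhere.

The matrices $(Q_{ij})$ of the chosen family are themselves independent over $\mathcal A$, since $(Q_{ij})=0$ forces $p=0$. By Lemma 4.1, the $E$-components of the $k$ vectors $\Psi(\theta)$ are independent almost everywhere. Thus $\dim W(\theta)=k$, and
$$\text{the projection }W(\theta)\to E\text{ is injective for a.e. }\theta. \tag{4.3}$$
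If $k=0$ we may take $\ell=0$, so assume $k\ge1$.

**Step 2: spanning vectors of small width.** Let $v$ be thin and let $w>0$. Take a triangulation as in the definition of thinness, and lift its edges so that they start at label $0$. For two edges $a,b$, we have $|v|\le w$ on the support of $C(a,b)$, and $|v|\le2w$ on the support of $\Theta(a,b)$.

Every relation can be written in terms of these edges. Apply Lemma 3.1 to the $N=9d^2+1$ series consisting of the $C(a,b)$ and the constant $-1$. It shows that $W(\theta)$ is spanned almost everywhere by finitely many bounded functions of $v$-width at most $(6N+4)w$. Neither $N$ nor $W$ depends on $w$.

**Step 3: $W$ is constant.** Fix a typical $\theta$, and restrict these spanning functions to the orbit $s\mapsto\theta e^{isv}$. After multiplication by a scalar exponential, each agrees almost everywhere with an entire function bounded by a constant times $e^{(6N+4)w|s|}$. The wedge product of a suitable $k$ of them is an entire function $P\not\equiv0$ with
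$$\log\|P(s)\|\le k(6N+4)w|s|+O(1).$$

So $s\mapsto W(\theta e^{isv})$ agrees almost everywhere with a holomorphic map $\Phi_\theta$ from $\mathbb C$ to the Grassmannian, given in Plücker coordinates by $P$. By the identity theorem, $\Phi_\theta$ does not depend on $w$.

Away from the zeros of $P$, the pullback of the Fubini–Study area form is a constant multiple of $\Delta\log\|P\|$. Apply Jensen's formula to the subharmonic function $\log\|P\|$. It shows that the disc $|s|\le R$ has pulled-back area at most $C_dwR+O(1)$. Letting $w\to0$ along a sequence, we see that this area is $o(R)$.

Let $e(\theta)$ be the pulled-back area of the rectangle $[0,1]+i[-1,1]$. Then $\sum_{n<R}e(\theta e^{inv})=o(R)$ for almost every $\theta$. By Birkhoff's theorem, $e=0$ almost everywhere. Hence $\Phi_\theta$ is constant, and $W$ is invariant under translation by $e^{iv}$.

The translations preserving a measurable map, up to null sets, form a closed subgroup. Since $Y$ is admissible, $W$ is constant almost everywhere. By (4.3), this constant subspace lies in the graph of a linear functional $\ell$ on $E$. Comparing Fourier coefficients finishes the proof. ∎

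## 5. Bounded Teichmüller orbits

**Proposition 5.1.** *If $\{g_tX:t\ge0\}$ is relatively compact in its stratum, then $L^2(X,L)$ contains no decaying vector, for any $L$.*

*Proof.* Suppose $f$ is a decaying unit vector. Let $\mathcal K$ be the $\omega$-limit set of $X$. By Lemma 4.2 it contains an admissible surface $Y$. Choose $t_n\to\infty$ with $g_{t_n}X\to Y$.

Identify these surfaces with $Y$ by a common triangulation. Their vertical periods are homomorphisms $y_n:H\to\mathbb R$ converging to $y$. Pass to a subsequence such that:

- the holonomies of their bundles converge to that of a bundle on $Y^\circ$, which we use on $Y$;
- the images $m_n$ of $\sigma_f$ under $\lambda\mapsto\exp(i\lambda e^{t_n}y_n)\in\widehat H$ converge to a probability measure $m$.

Write $\widehat m(\gamma)=\int\overline{\chi(\gamma)}\,dm(\chi)$. Since $f$ is decaying, $\widehat m(\gamma)=0$ whenever $y(\gamma)\neq0$. Thus $m$ is invariant under $\mathbb T$.

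**Step 1: rectangles at small scales.** Choose $s_k\to-\infty$ such that $g_{s_k}Y$ converges to some $Z\in\mathcal K$. The surface $Z$ has no vertical or horizontal saddle connections, so it has a zippered rectangle decomposition [V1, Y].

The horizontal sides of the rectangles lie in a horizontal segment with no point of $\Sigma$ in its interior. The vertical sides lie on separatrices. The decomposition persists near $Z$, with the same combinatorics and continuously varying side lengths. For some $\varepsilon>0$, each open rectangle can be prolonged by $\varepsilon$ upward and downward to a rectangle immersed in the complement of $\Sigma$. This too holds uniformly near $Z$.

Fix $s=s_k$ with $k$ large. For large $n$, the surface $X_n=g_{s+t_n}X$ carries this decomposition, as does its limit $g_sY$. In Steps 1–4 we measure heights and frequencies on $X_n$ and $g_sY$. We still write $y_n$ and $y$ for their periods, and we write $\sigma_n$ for the spectral measure of $f$ on $X_n$. This rescaling changes neither $\mathbb T$, $\mathcal A$ nor $m_n$. In particular, $m_n$ is the image of $\sigma_n$ under $\lambda\mapsto e^{i\lambda y_n}$. *The constants $B$, $B'$ and $D$ below are independent of $k$ and $n$.*

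Lift the rectangles in a combinatorially fixed way. Let the $i$-th lift have width $w_i$ and height range $J_i$. A unit parallel section on it defines $a_i\in\mathcal H$, supported on the leaves crossing it. We have $a_i\in\mathcal M_0$: use the arc which follows a separatrix, crosses the rectangle, and follows a separatrix to $\Sigma$.

For $a\in\mathcal M_0$ and compactly supported $F\in L^2(\mathbb R)$, consider the section $a(\text{leaf})F(\text{height})$ on the cover. Summing its $H$-translates gives a section $[a,F]$ on the surface. We have $V_t[a,F]=[a,F(\cdot+t)]$. With $\widehat F(\lambda)=\int F(h)e^{-i\lambda h}dh$, unfolding and Plancherel's theorem give
$$\langle V_t[a,F],[b,G]\rangle=\sum_{\beta\in H}\langle a,\beta b\rangle\,\frac1{2\pi}\int\widehat F(\lambda)\overline{\widehat G(\lambda)}\,e^{i\lambda(t+y_n(\beta))}\,d\lambda. \tag{5.1}$$

**Step 2: approximating $f$.** Let $\varphi_i=1_{J_i}*\kappa$, where $\kappa$ is a smooth probability density supported in $(-\varepsilon,\varepsilon)$. Regarded as functions on the prolonged rectangles, the $\varphi_i$ push forward to a partition of unity on $X_n$.

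Let $F_i(h)$ be $\varphi_i(h)$ times the average of $f$ over the horizontal segment at height $h$ in the $i$-th prolonged rectangle. On $X$, these rectangles have widths tending to zero. So (2.1) gives
$$\Big\|f-\sum_i[a_i,F_i]\Big\|\to0\qquad(n\to\infty). \tag{5.2}$$

Put $u_\lambda=[a_i,e^{i\lambda\cdot}\varphi_i]$. Then $\widehat F_i(\lambda)=w_i^{-1}\langle f,u_\lambda\rangle$. The generator acts by $A[a,F]=[a,-iF']$, so $\|(A-\lambda-i)u_\lambda\|$ is bounded uniformly in $\lambda$, $n$ and $k$. By Cauchy–Schwarz,
$$|\widehat F_i(\lambda)|^2\le B'\int\frac{d\sigma_n(\lambda')}{1+(\lambda-\lambda')^2}. \tag{5.3}$$

**Step 3: passing to the limit.** Let $\mu^n_{ij}$ be the image of the complex measure $\frac1{2\pi}\widehat F_i\overline{\widehat F_j}\,d\lambda$ under $\lambda\mapsto e^{i\lambda y_n}$. The $F_i$ have uniformly bounded supports, so there is $D$ such that $\widehat\mu^n_{ij}(\gamma)=0$ when $|y_n(\gamma)|\ge D$.

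By (5.3), $|\mu_{ij}^n|\le Bm_n'$, where $m'_n$ is the image of the convolution of $\sigma_n$ with the Cauchy density. Its Fourier coefficients are $e^{-|y_n(\gamma)|}\widehat m_n(\gamma)$. They converge to $\widehat m(\gamma)$, since $\widehat m$ vanishes outside $\ker y$. Along a subsequence, therefore,
$$\mu_{ij}^n\to\mu_{ij}=q_{ij}\,m,\qquad|q_{ij}|\le B,$$
and $\widehat\mu_{ij}(\gamma)=0$ for $|y(\gamma)|>D$.

Apply (5.1) and (5.2) with $t=-y_n(\gamma)$, and let $n\to\infty$. We obtain
$$\widehat m(\gamma)=\sum_{i,j}\sum_{\beta\in H}\langle a_i,\beta a_j\rangle_{g_sY}\ \widehat\mu_{ij}(\gamma-\beta)\qquad(\gamma\in H). \tag{5.4}$$
To justify the limit, note that for fixed $\gamma$ only itineraries of bounded length through the rectangles contribute. There are finitely many of these. Each contributes its width times a phase, and both converge.

**Step 4: restricting to a coset of $\mathbb T$.** Let $G\in L^\infty(m)$ and $h\in\Gamma$. Let $G_h(\chi)$ be the coefficient of $z^h$ in the function $\theta\mapsto G(\chi\theta)$ on $\mathbb T$. Since $m$ is $\mathbb T$-invariant, the Fourier coefficients of $G_hm$ equal those of $Gm$ on $y^{-1}(h)$ and vanish elsewhere. So if those of $Gm$ vanish on $y^{-1}(h)$, then $G_h=0$ almost everywhere.

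Apply this first to $q_{ij}$ with $|h|>D$. For $m$-almost every $\chi$, the functions $Q_{ij}(\theta)=q_{ij}(\chi\theta)$ lie in $\mathcal A$, are bounded by $B$, and have series supported in $[-D,D]$. Next, for each $h$, use (5.4) and apply it to
$$G(\chi)=\sum_{i,j}\ \sum_{|y(\beta)-h|\le D}\langle a_i,\beta a_j\rangle_{g_sY}\,\chi(\beta)\,q_{ij}(\chi)-1 .$$
For $m$-almost every $\chi$ we get
$$\sum_{i,j}Q_{ij}\,C_{g_sY}(a_i,a_j)=1, \tag{5.5}$$
where the correlation series are formed with $\chi$.

**Step 5: the contradiction.** Fix one $\chi$ for which this holds for all large $k$. Let $\ell$ be the functional of Proposition 4.3 for $Y$ and $\chi$.

The surfaces $Y$ and $g_sY$ have the same vertical leaves, the same step functions and the same jumps. Their transverse measures differ by the factor $e^s$. Identifying both period groups with $H/\ker y$, we can read (5.5) as the relation $\sum Q_{ij}C_Y(a_i,a_j)=e^{-s}$ on $Y$. Hence
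$$e^{-s_k}=\ell\Big(\text{constant coefficient of }\sum_{i,j}Q_{ij}\,\Theta(a_i,a_j)\Big).$$

The constant coefficient involves only those terms of $\Theta(a_i,a_j)$ whose exponent, measured on $g_{s_k}Y$, lies in $[-D,D]$. Near $Z$, each $a_i$ is a combinatorially fixed sum of lifted edges of bounded length with unit sections. By the uniformity in (4.1), the total norm of these terms is bounded independently of $k$. The coefficients of $Q_{ij}$ are at most $B$. So $e^{-s_k}$ is bounded, contradicting $s_k\to-\infty$. ∎

## 6. Squares and their limits

An *$r$-square* is a square $S$ with horizontal and vertical sides of length $r$, concentric with a flat disc of radius $r$ embedded in $X^\circ$. Trivialize $L$ over $S$ by a unit parallel section. For $F\in L^2(-r/2,r/2)$, let $u_F$ be the section equal to $F(\text{height})$ on $S$ and to zero elsewhere.

Let $I$ be the middle horizontal segment of $S$. For $p\in I$, let $\tau$ range over all real times at which the orbit of $p$ lies in $I$. Let $\operatorname{hol}(p,\tau)$ be the corresponding transport phase. Put
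$$\mathbf c=\int_I\sum_\tau\operatorname{hol}(p,\tau)\,\delta_\tau\,dp .$$
Return times are $r$-separated, so the variation of $\mathbf c$ on unit intervals is bounded in terms of $r$.

The function $t\mapsto\langle V_tu_F,u_F\rangle$ is the convolution of $\mathbf c$ with the autocorrelation of $F$. By adding translates, this formula extends to every compactly supported $F$. Thus $\mathbf c$ is positive definite. By the Bochner–Schwartz theorem, $\mathbf c(t)=\int e^{i\lambda t}d\nu(\lambda)$ as a distribution, for a positive measure $\nu$, and
$$\sigma_{u_F}=|\widehat F|^2\nu .$$
We call $\nu$ the *measure of the square*. If the twisted surface has singular spectrum, then $\nu$ is singular.

Let $\mathcal I$ be the partition of $\mathbb R$ into the intervals $[j,j+1)$, $j\in\mathbb Z$. The Sobolev inequality on each interval and Plancherel's theorem give
$$\sum_{J\in\mathcal I}\sup_J|\widehat F|^2\le C_r\|u_F\|^2 . \tag{6.1}$$

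A return at time $\tau$, closed up along $I$, is a loop $\gamma$ with $y(\gamma)=\tau$. Let $\chi$ be a character of $H_1(X^\circ;\mathbb Z)$. Multiplying each phase by $\chi(\gamma)$ amounts to changing $L$. Let $\nu_\chi$ be the resulting measure of the square. It is vaguely continuous in $\chi$, and
$$\nu_{\chi e^{-i\lambda y}}=\nu_\chi(\,\cdot+\lambda). \tag{6.2}$$

**Lemma 6.1.** *Let $X_n$ be twisted surfaces of complexity at most $\xi$, containing $r$-squares with measures $\nu_n$. After passing to a subsequence, there are a twisted surface $Y$ of complexity at most $\xi$ and area at most one, an $r$-square in $Y$, and homomorphisms $y_n\to y$ on $H_1(Y^\circ;\mathbb Z)$, such that for all real sequences $\lambda_n$,*
$$e^{-i\lambda_ny_n}\to\chi\quad\Longrightarrow\quad\nu_n(\,\cdot+\lambda_n)\to\nu_\chi\ \text{ vaguely}. \tag{6.3}$$
*The same implication holds along further subsequences. If the $X_n$ lie in one stratum and leave every compact subset of it, then $Y$ has smaller complexity than the $X_n$.*

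*Proof.* We may assume that the $X_n$ lie in one stratum. Let $\omega_n$ be their Abelian differentials, and let $p_n$ be the centres of the squares. Give $X_n^\circ$ its complete hyperbolic metric.

The injectivity radius at $p_n$ is bounded below. Otherwise, by the collar lemma, $p_n$ would lie on the middle circle of a homotopically nontrivial annulus $\{|\operatorname{Re}w|<M_n\}/2\pi i\mathbb Z$ with $M_n\to\infty$. Expand $\omega_n$ in a Fourier series on this annulus. The area bound shows that the flat length of the middle circle tends to zero. The circle would then lie in the embedded flat disc about $p_n$, which is impossible.

We now use Deligne–Mumford compactness in its hyperbolic form [Hu, Ch. IV]. Along a subsequence, $(X_n^\circ,p_n)$ converges smoothly on compact sets to a pointed hyperbolic surface $Y^\circ$ of finite area. Topologically, $Y^\circ$ is a component of the complement of the closed geodesics whose lengths tend to zero. If there are such geodesics, the complexity drops. If there are none, the marked Riemann surfaces and their unit-area differentials subconverge, so the $X_n$ subconverge in their stratum.

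By the area bound, the $\omega_n$ subconverge locally uniformly to a square-integrable holomorphic form $\omega$ on $Y^\circ$. It extends holomorphically across the punctures. By the Schwarz lemma and Hurwitz's theorem, the flat discs subconverge to an embedded flat disc of radius $r$. In particular $\omega\neq0$. By Hurwitz's theorem again, $\omega$ has no zeros in $Y^\circ$. Passing to a further subsequence, the holonomies of the bundles converge on $H_1(Y^\circ;\mathbb Z)$. This defines $Y$. Let $y_n$ be the periods of $\operatorname{Im}\omega_n$ on this group.

For almost every point of the middle segment of the limit square, the vertical orbit avoids the punctures and the endpoints of the segment. Over a bounded time interval it stays in a compact part of $Y^\circ$. Its return times and phases are therefore the limits of those on $X_n$, with the same homology classes.

By dominated convergence, $e^{-i\lambda_n\tau}\mathbf c_n$ converges vaguely to the return measure of $Y$ twisted by $\chi$. The variations on unit intervals are uniformly bounded, so the convergence holds for tempered distributions. Taking Fourier transforms gives (6.3). ∎

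**Lemma 6.2.** *In Lemma 6.1, suppose that $Y$ has singular spectrum for every flat Hermitian line bundle. Let $f_n$ be unit vectors on $X_n$ such that*
$$\sup_{|t|\ge\delta}|\langle V_tf_n,f_n\rangle|\to0\quad\text{for every }\delta>0. \tag{6.4}$$
*Then $\langle u_n,f_n\rangle\to0$ for any unit vectors $u_n=u_{F_n}$ on the squares.*

*Proof.* It suffices to prove this along some subsequence of any given subsequence. Put $\sigma_n=\sigma_{f_n}$ and $\chi_n(\lambda)=e^{-i\lambda y_n}$. We may assume that the images of $\sigma_n$ under $\chi_n$ converge to a measure $m$. By (6.4), $m$ is invariant under the flow $\chi\mapsto\chi e^{-isy}$.

Choose a continuous compactly supported $\kappa\ge1_{[-1,1]}$. Define a finite measure $\mu$ on the character torus by
$$\int M\,d\mu=\iint M(\chi e^{-isy})\,\kappa(s)\,d\nu_\chi(s)\,dm(\chi).$$

We claim that $\mu\perp m$. Let $\Omega$ be the Borel set of characters $\chi$ for which $\nu_\chi$ has infinite upper density at $0$. Each $\nu_\chi$ is singular. By (6.2) and the differentiation theorem, the set $\{s:\chi e^{-isy}\in\Omega\}$ is Lebesgue-null and carries $\nu_\chi$. So $\Omega$ carries $\mu$, while invariance and Fubini's theorem give $m(\Omega)=0$.

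Given $\varepsilon>0$, choose a continuous $M$ with $0\le M\le1$, $\int M\,dm<\varepsilon$ and $\int(1-M)\,d\mu<\varepsilon$. Put $M_n=M\circ\chi_n$. Then
$$\limsup\|M_n(A)f_n\|^2\le\varepsilon.$$
Cauchy–Schwarz on each $J\in\mathcal I$, followed by (6.1), gives
$$|\langle(1-M_n(A))u_n,f_n\rangle|^2\le C_r\sum_{J\in\mathcal I}\sigma_n(J)\int_J(1-M_n)\,d\nu_n .$$
The sum is at most
$$\int\Big(\int\kappa(\lambda'-\lambda)\,(1-M_n(\lambda'))\,d\nu_n(\lambda')\Big)d\sigma_n(\lambda).$$

By (6.3) and compactness of the torus, the inner integral differs by $o(1)$, uniformly in $\lambda$, from the value at $\chi_n(\lambda)$ of the continuous function
$$\chi\mapsto\int\kappa(s)\big(1-M(\chi e^{-isy})\big)\,d\nu_\chi(s).$$
So the double integral tends to $\int(1-M)\,d\mu$. Hence $\limsup|\langle u_n,f_n\rangle|\le(1+\sqrt{C_r})\sqrt\varepsilon$. ∎

## 7. Proof of Theorem B

### 7.1. A dichotomy at every large scale

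Call a unit vector $f$ *balanced* if $\mathbb E(|f|^2\mid\mathrm{Inv})\le2$, where $\mathrm{Inv}$ is the $\sigma$-algebra of vertically invariant sets.

**Lemma 7.1.** *The spectral measure of any unit vector is also that of a balanced vector on a twisted surface of the same complexity.*

*Proof.* Put $\psi=\frac12\big(1+\mathbb E(|f|^2\mid\mathrm{Inv})\big)$. In each flow box, $\psi$ is an integrable function of $x$ alone, bounded below by $1/2$. Replace the local coordinate $x$ by $\int\psi\,dx$. This gives a translation structure with the same cone angles and the same vertical flow. Its area form is $\psi\,dx\,dy$, of total mass one. The vector $\psi^{-1/2}f$ is balanced and has the same spectral measure. ∎

Fix $\xi$, and put $\rho=(32\pi\xi)^{-1/2}$ and $c_0=1/(2\sqrt\xi)$.

**Lemma 7.2.** *Let $K\ge1$ be an integer and put $r=\rho/(8K)$. Let $f$ be a balanced vector with nonatomic spectral measure, on a twisted surface $X$ of complexity at most $\xi$. For every sufficiently large $t$, one of the following holds on $g_tX$.*

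**(S)** *There is an $r$-square with a unit vector $u_F$ such that $|\langle u_F,f\rangle|\ge r/5$.*

**(C)** *There are $b\in[r,2r]$ and $\zeta\in\mathbb C$ with $|\zeta|=1$ such that $\big\|K^{-1}\sum_{k=0}^{K-1}\zeta^kV_{kb}f\big\|\ge c_0$.*

*Proof.* By the *mass* of a set we mean the integral of $|f|^2$ over it.

Since $d\le\xi$, the $2\rho$-neighbourhood of $\Sigma$ in $g_tX$ has area at most $4\pi d\rho^2\le1/8$. The $\rho$-neighbourhood stays inside it under the vertical flow for time $\rho$, which is time $\rho e^t$ on $X$. By the $L^1$ ergodic theorem and balancedness, the $\rho$-neighbourhood has mass at most $1/4+o(1)$.

Every point outside the $\rho$-neighbourhood is the centre of an immersed flat disc of radius $\rho$. Call the point *good* if the concentric disc of radius $r$ is embedded, and *bad* otherwise. For large $t$, one of these two sets has mass at least $1/3$.

**Good points.** Choose a maximal $r/2$-separated set of good points. By area, it has at most $16/(\pi r^2)$ elements. The $r$-squares centred at them cover the good points. If the good points have mass at least $1/3$, then one square has mass at least $\pi r^2/48>(r/5)^2$. Its width on $X$ is $re^{-t}$, so (2.1) gives (S).

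**Bad points.** At a bad point, the immersion of the $\rho$-disc identifies two points differing by a vector of length less than $2r$. By continuation, it identifies all pairs of points differing by this vector. So the point lies in a maximal cylinder of circumference at most $2r$, at distance at least $\rho/2$ from its boundary.

A core curve of one such cylinder is too short to cross another. The cores are therefore disjoint and pairwise nonhomotopic, and there are at most $\xi$ of them. Suppose the bad points have mass at least $1/3$. Then in one of these cylinders, the set $Z$ of points at distance at least $\rho/2$ from the boundary has mass at least $1/(3\xi)$.

Let $(a_0,b_0)$, with $b_0\ge0$, be the period of its core on $g_tX$. We claim that $b_0e^t\to\infty$ as $t\to\infty$. Otherwise, along a sequence of times, these cylinders have bounded circumference on $X$, so one cylinder recurs. Its circumference on $g_tX$ stays bounded along that sequence, so it is vertical. But a vertical cylinder has pure point spectrum, so $f$ vanishes on it. This proves the claim.

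Choose an integer multiple $b=jb_0$ in $[r,2r]$. For $0\le k<K$ we have $kb<\rho/2$, so a vertical segment of length $kb$ starting in $Z$ stays in the cylinder. It ends at the same point as the horizontal segment with displacement $-kja_0$. The two paths differ by $kj$ turns around the core. Thus, for a suitable $\zeta$ of modulus one,
$$\zeta^kV_{kb}f=U_{s_k}f\quad\text{on }Z,\qquad|s_k|\le\frac{4r^2K}{b_0e^t},$$
where $U$ is the horizontal flow of $X$. Since $s_k\to0$, the average in (C) has norm at least $(3\xi)^{-1/2}-o(1)$. This exceeds $c_0$ for large $t$. ∎

The squared norm in (C) is at most $1/K+\sup_{|s|\ge r}|\langle V_sf,f\rangle|$. So if $K>c_0^{-2}$, alternative (C) eventually fails along any sequence satisfying (6.4).

### 7.2. There are no decaying vectors

Suppose some twisted surface carries a decaying unit vector $f$. Choose such a surface $X$ of least complexity. Every twisted surface of smaller complexity then has singular spectrum, by the Riemann–Lebesgue lemma.

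By Lemma 7.1 we may take $f$ balanced. Its spectral measure has no atoms. By Proposition 5.1, there are $t_n\to\infty$ such that $X_n=g_{t_n}X$ leaves every compact subset of the stratum. Regarded as a sequence of vectors on the $X_n$, the vector $f$ satisfies (6.4).

Fix $K>c_0^{-2}$. Then (S) holds for all large $n$. Apply Lemma 6.1 to these squares. The limit surface has smaller complexity, so Lemma 6.2 applies and contradicts (S).

Thus **no twisted surface has a decaying vector, and every twisted surface has singular spectrum.** In particular, the hypothesis on $Y$ in Lemma 6.2 always holds.

### 7.3. Proof of part (1)

Suppose there are unit vectors $f_n$, on twisted surfaces $X_n$ of complexity at most $\xi$, with $\limsup_t|\langle V_tf_n,f_n\rangle|\to0$.

Write $f_n=f_n^p+f_n^c$ for the pure point and continuous parts. The correlation of $f_n^p$ is almost periodic, so it is arbitrarily close to $\|f_n^p\|^2$ on sets of positive density. By Wiener's theorem, the correlation of $f_n^c$ tends to zero in density. Hence $\|f_n^p\|\to0$. We may therefore assume that the spectral measures are nonatomic and, by Lemma 7.1, that the $f_n$ are balanced.

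Fix $K>c_0^{-2}$. Choose $t_n$ so large that Lemma 7.2 applies and that, on $g_{t_n}X_n$,
$$\sup_{|s|\ge1/n}|\langle V_sf_n,f_n\rangle|\to0 .$$
Then (6.4) holds, so (S) holds for large $n$. This contradicts Lemmas 6.1 and 6.2. ∎

### 7.4. Proof of part (2)

**Lemma 7.3.** *Given $\xi$, $r$ and $\varepsilon>0$, there is an integer $q\ge1$ with the following property. Let $\nu$ be the measure of an $r$-square in a twisted surface of complexity at most $\xi$, and let $J\in\mathcal I$. Then there is a union $B_J\subset J$ of dyadic intervals of length $2^{-q}$ with $|B_J|\le\varepsilon$ and $\nu(J\setminus B_J)\le\varepsilon$.*

*Proof.* By (6.2) we may take $J=[0,1)$. Suppose there are counterexamples $\nu_n$ with $q=n$. By Lemma 6.1 and §7.2, a subsequence converges vaguely to a singular measure $\nu$.

Choose a compact Lebesgue-null subset of $[0,1]$ carrying all but $\varepsilon/2$ of $\nu|_{[0,1]}$. Cover a relative neighbourhood of it by finitely many dyadic intervals of total length at most $\varepsilon$. By vague convergence, their complement in $J$ has $\nu_n$-measure at most $\varepsilon$ for large $n$. This is a contradiction. ∎

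We finish with a standard entropy averaging argument (compare [HS]). Suppose that each cell of a partition $\mathcal P$ is split into $M$ cells of a partition $\mathcal P'$. Let $B$ be a union of cells of $\mathcal P'$, with at most $\varepsilon M$ of them in each cell of $\mathcal P$. Conditioning on membership in $B$ gives, for any probability measure $\sigma$,
$$\operatorname{Ent}_\sigma(\mathcal P'\mid\mathcal P)\le\log M+\log2-\sigma(B)\log(1/\varepsilon). \tag{7.1}$$

Let $f$ be balanced, with nonatomic and compactly supported spectral measure. Let $\sigma_t$ be its spectral measure on $g_tX$. Given $K$, put $r=\rho/(8K)$ and choose an integer $p$ with $2^p\ge2\pi/r$. Let $\mathcal P$ be the partition into dyadic intervals of length $2^p$.

**In case (C)**, the set
$$\Big\{\lambda:\ \Big|K^{-1}\sum_{k<K}\zeta^ke^{ikb\lambda}\Big|^2\ge c_0^2/2\Big\}$$
has $\sigma_t$-measure at least $c_0^2/2$. It lies within distance $O(1/(c_0Kr))=O_\xi(1)$ of a translate of $(2\pi/b)\mathbb Z$. So it is covered by a union $B$ of intervals of $\mathcal I$ occupying a proportion $O_\xi(1/K)$ of each cell of $\mathcal P$. Fix $K$, depending only on $\xi$, so large that the subtracted term in (7.1) is at least $2$. This fixes $r$ and $p$.

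**In case (S)**, take $B=\bigcup_JB_J$ from Lemma 7.3. By (6.1), $\sigma_{u_F}(\mathbb R\setminus B)\le C_r\varepsilon$. Therefore
$$r/5\le|\langle u_F,f\rangle|\le\sigma_t(B)^{1/2}+(C_r\varepsilon)^{1/2}.$$
For small $\varepsilon$ this gives $\sigma_t(B)\ge r^2/100$. Fix such an $\varepsilon$ with $(r^2/100)\log(1/\varepsilon)\ge2$. This fixes $q$.

Let $\mathcal P'$ be the partition into dyadic intervals of length $2^{-q}$. Put $M=2^{p+q}$, which depends only on $\xi$. In both cases, (7.1) gives
$$\operatorname{Ent}_{\sigma_t}(\mathcal P'\mid\mathcal P)\le\log M-1\qquad\text{for all large }t.$$

Let $\mathcal D_n$ be the partition into dyadic intervals of length $M^{-n}$. Take $e^t=2^pM^n$ and sum over $n$. This gives
$$\limsup_{n\to\infty}\frac{\operatorname{Ent}_{\sigma_f}(\mathcal D_n)}{n\log M}\le1-c,\qquad c=\frac1{\log M}. \tag{7.2}$$
By Lemma 7.1, (7.2) holds for every unit vector with nonatomic, compactly supported spectral measure.

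Now let $\sigma$ be a probability measure of maximal spectral type. Write $\mathcal D_n(\lambda)$ for the cell containing $\lambda$, and put
$$\Omega=\Big\{\lambda:\ \liminf_{n\to\infty}\frac{-\log\sigma(\mathcal D_n(\lambda))}{n\log M}\le1-c\Big\}.$$
For $\alpha>1-c$, each point of $\Omega$ lies, for infinitely many $n$, in one of the at most $M^{\alpha n}$ cells of $\mathcal D_n$ of measure at least $M^{-\alpha n}$. Hence $\dim_H\Omega\le1-c$.

The set $\Omega$ contains all atoms of $\sigma$. Suppose its complement has positive measure. Restrict $\sigma$ to a bounded part of the complement with positive measure, and normalize. The result is the spectral measure of a unit vector, and it is nonatomic and compactly supported. By Fatou's lemma it violates (7.2).

So $\Omega$ carries $\sigma$, and hence every spectral measure. Taking the smaller of the constants in parts (1) and (2) completes the proof of Theorem B. ∎
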